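\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\Ai}{\mathsf A}
\newcommand{\bA}{\mathbf A}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\title{Operator level limits of matrix Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The local limits of the Gaussian and Laguerre ensembles are spectra of random differential operators. We prove that the real and complex matrix Brownian motions have operator limits as well, answering a question of Vir\'ag. At the soft edge the limit is the stochastic Airy operator plus a Brownian motion whose kernel is white noise, renormalized by an infinite constant. Its spectrum is the Airy line ensemble. For an operator with an eigenbasis, such a renormalized sum exists exactly when the resolvent is Hilbert--Schmidt. We also obtain the bulk and hard edge limits, and show that the operator level hard-to-soft transition holds for the whole time evolution. An imaginary coupling constant gives an operator limit for the weakly non-Hermitian elliptic ensemble.
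\end{abstract}

\section{Introduction}

Fix $\beta\in\{1,2\}$. The size $n$ Hermitian Brownian motion $W^{(n)}_t$ is a real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix. Its entries on and above the diagonal are independent Brownian motions, with $\E|W_{jk}(t)|^2=t$ for $j<k$ and $\E W_{jj}(t)^2=2t/\beta$. The eigenvalues perform Dyson Brownian motion, and at time $1$ they have the Gaussian $\beta$-ensemble density
\[
\frac1{Z_{n,\beta}}\prod_{j<k}|\lambda_j-\lambda_k|^\beta\prod_{k=1}^n e^{-\beta\lambda_k^2/4}.
\]
For an integer $\nu\ge0$, let $X^{(n)}_t$ be the $n\times(n+\nu)$ matrix of independent real or complex Brownian motions with $\E|X_{jk}(t)|^2=t$. The squared singular values of $X^{(n)}_1$ form the Laguerre $\beta$-ensemble with parameter $\nu$.

At a fixed time these matrices converge to differential operators. Let $U_n$ be the Householder transformation for which $T_n=U_n^*W^{(n)}_1U_n$ is tridiagonal with negative off-diagonal entries \cite{DE}. Identify $\CC^n$ isometrically with the step functions of mesh $n^{-1/3}$ on $[0,n^{2/3}]$. The next result goes back to Ram\'irez, Rider and Vir\'ag; this form of it is due to Li, Valk\'o and Xu.

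\begin{theorem}[Soft edge limit, \cite{RRV,LVX}]\label{t:soft}
Let $\Ai=-\frac{d^2}{dx^2}+x+\frac2{\sqrt\beta}B'$ be the stochastic Airy operator on $L^2(\R_+)$ with Dirichlet boundary condition. There is a coupling in which the inverse of $\Ai^{(n)}=n^{1/6}(T_n+2\sqrt n)$ converges to $\Ai^{-1}$ in Hilbert--Schmidt norm, in probability.
\end{theorem}

The hard edge is described by the stochastic Bessel operator of Ram\'irez and Rider,
\[
-e^{(\nu+1)x+\frac2{\sqrt\beta}B(x)}\frac d{dx}\,e^{-\nu x-\frac2{\sqrt\beta}B(x)}\frac d{dx}.
\]
Let $\mathsf G_\nu$ be a real, unitarily equivalent copy of it on $L^2(\R_+)$. For $\nu\ge2$ we take the copy used by Dumaz, Li and Valk\'o \cite{DLV}.

\begin{theorem}[Hard edge limit and hard-to-soft transition, \cite{RR,DLV}]\label{t:hard}
For each $k$, the $k$ smallest eigenvalues of $nX_1^{(n)}X_1^{(n)*}$ converge in law to those of $\mathsf G_\nu$. There is a coupling in which $a^{4/3}(\mathsf G_{2a}-a^2)^{-1}\to\Ai^{-1}$ a.s.\ in Hilbert--Schmidt norm as $a\to\infty$.
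\end{theorem}

The time evolution is well understood on the level of eigenvalues. At the soft edge Dyson Brownian motion converges to the Airy$_\beta$ line ensemble \cite{CH,So,GXZ,HZ}. For $\beta=2$ the hard edge analogue is the Bessel line ensemble \cite{Wu}. Infinite systems with general initial configurations are constructed in \cite{KT,Ts}.

Vir\'ag \cite{V} asked whether matrix valued Brownian motion also has operator limits. Holcomb and Paquette \cite{HP} built tridiagonal processes whose eigenvalues follow Dyson Brownian motion. Edelman, Jeong and Nissim \cite{EJN} tridiagonalized the matrix anew at each time, studied a fixed number of the entries, and proposed a time dependent Airy operator on that basis. To our knowledge no operator limit has been proved.

We tridiagonalize only once, at the initial time, and keep that basis. The later increments then converge to the infinite Hermitian Brownian motion $W_t$, whose entries in any (real, if $\beta=1$) orthonormal basis are distributed as above. Its kernel is a Hermitian white noise on $\R_+^2$. It is not an operator, since each of its columns has infinite norm, so the sum $\Ai+W_t$ has to be given a meaning.

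We allow a self-adjoint operator to live on a closed subspace, and we extend its resolvent by zero. Write $\|\cdot\|_2$ for the Hilbert--Schmidt norm. We say that $A_n(t)\to A(t)$ \emph{in the resolvent sense} if for every $T$
\[
\sup_{0\le t\le T}\big\|(A_n(t)-i)^{-1}-(A(t)-i)^{-1}\big\|_2\to0\qquad\text{in probability.}
\]

\begin{theorem}[Operator limit of Hermitian Brownian motion]\label{t:main}
Let $W$ be independent of $\Ai$, and let $\Pi_\Lambda$ be the spectral projection of $\Ai$ onto $(-\infty,\Lambda]$. The limit
\begin{equation}\label{e:main}
\Ai(t)=\lim_{\Lambda\to\infty}\Big(-\frac{d^2}{dx^2}+x+\frac2{\sqrt\beta}B'+\Pi_\Lambda W_t\Pi_\Lambda+\frac{2\sqrt\Lambda}{\pi}\,t-\frac{t^2}4\Big)
\end{equation}
exists in the resolvent sense. Almost surely, $\Ai(t)$ is for all $t\ge0$ a densely defined self-adjoint operator on $L^2(\R_+)$ with Hilbert--Schmidt resolvent. There is a coupling in which
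\begin{equation}\label{e:Ant}
n^{1/6}\Big(U_n^*W^{(n)}_{1+tn^{-1/3}}U_n+2\sqrt n\Big)+n^{1/3}t-\frac{t^2}4\ \to\ \Ai(t)
\end{equation}
in the resolvent sense.
\end{theorem}

The spectra in \eqref{e:Ant} therefore converge, locally uniformly in $t$. So the spectrum of $\Ai(t)$ is the Airy$_\beta$ line ensemble, up to sign and time scale. For $\beta=2$, minus the ground state energy of $\Ai(2u)$ is the Airy$_2$ process.

The operator also carries information that the line ensemble does not. At a fixed time the lowest eigenvalue in \eqref{e:Ant} is tight and the limiting spectrum is simple, so the eigenvectors converge up to phases. The squared overlap of the $j$th eigenvector at time $0$ with the $k$th at time $t$ thus converges to $|\langle\psi_j(0),\psi_k(t)\rangle|^2$, where the $\psi_k(t)$ are the eigenfunctions of $\Ai(t)$. These limits sum to one over $k$. This describes, for Gaussian noise, the critical window of the noise sensitivity transition found in \cite{BLZ}.

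Moreover, the convergence is in probability for a given noise, so it holds jointly for correlated noises. For independent copies $G_0,\dots,G_d$ of $W_1^{(n)}$, the edge eigenvalues of $G_0+n^{-1/6}\sum_ku_kG_k$ therefore have a joint limit at any finite set of points $u\in\R^d$.

The construction works for a general operator, under a sharp condition.

\begin{theorem}[Existence of the renormalized sum]\label{t:iff}
Let $A$ be a deterministic self-adjoint operator with an orthonormal eigenbasis (real if $\beta=1$) and eigenvalues $\lambda_j$. Let $\Pi_N$ project onto the first $N$ basis vectors, and regard $A_N(t)=\Pi_N(A+W_t)\Pi_N$ as an operator on the range of $\Pi_N$.
\begin{enumerate}
\item[(i)] If $\sum_j(1+\lambda_j^2)^{-1}<\infty$, then $A_N(t)+t\sum_{j\le N}\lambda_j/(1+\lambda_j^2)$ converges in the resolvent sense to a process of densely defined self-adjoint operators.
\item[(ii)] If the sum diverges, then for every $t>0$ and every real sequence $c_N$, the resolvent $(A_N(t)+c_N-i)^{-1}$ converges strongly to $0$ in probability.
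\end{enumerate}
\end{theorem}

For the hard edge we use the space $L^2(\R_+)\oplus\big(L^2(\R_+)\oplus\ell^2\big)$ and the noise
\[
W^c_t=\begin{pmatrix}0&Y_t\\Y_t^*&0\end{pmatrix},
\]
where $Y$ has independent real or complex Brownian entries with $\E|Y_{jk}(t)|^2=2t$. For $r>0$ let $\mathsf D_{\nu,r}$ act on the subspace $L^2\oplus L^2\oplus\CC^\nu$ by
\[
(f,g,h)\mapsto r\,(\mathsf G_\nu^{1/2}g,\ \mathsf G_\nu^{1/2}f,\ 0).
\]
For the bulk, let $\mathsf S$ be a real self-adjoint operator whose spectrum is the Sine$_\beta$ process, such as the one constructed in \cite{VV17}. In the next theorem $\Pi_\Lambda$ is the spectral projection onto $[-\Lambda,\Lambda]$ of the operator being perturbed, and the noise is independent of that operator.

\begin{theorem}[Hard edge and bulk limits]\label{t:other}
As $\Lambda\to\infty$, the operators $\Pi_\Lambda(\mathsf D_{\nu,r}+W_t^c)\Pi_\Lambda$ converge in the resolvent sense to a process $\mathsf D_{\nu,r}(t)$. There are real $c_\Lambda$, depending only on $\mathsf S$, such that $\Pi_\Lambda(\mathsf S+W_t)\Pi_\Lambda+c_\Lambda t$ converges to a process $\mathsf S(t)$. For suitable couplings and random isometric embeddings that do not depend on $t$,
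\[
\begin{pmatrix}0&X^{(n)}_{r^2n+2t}\\X^{(n)*}_{r^2n+2t}&0\end{pmatrix}\to\mathsf D_{\nu,r}(t),\qquad\qquad W^{(n)}_{4n+t}\to\mathsf S(t)
\]
in the resolvent sense.
\end{theorem}

Let $\iota f=(f,f,0)/\sqrt2$. Then $\iota^*W^c\iota$ is an infinite Hermitian Brownian motion on $L^2(\R_+)$. This gives a coupling of the hard and soft edge evolutions.

\begin{theorem}[Dynamical hard-to-soft transition]\label{t:hts}
Couple $\mathsf G_{2a}$ and $\Ai$ as in Theorem \ref{t:hard}. Drive all the processes $\mathsf D_{2a,r}(t)$ by one independent noise $W^c$, and drive $\Ai(t)$ by $\iota^*W^c\iota$. Then, as $a\to\infty$ with $2a$ an integer,
\[
\mathsf D_{2a,\,2a^{-1/3}}(t)-2a^{2/3}\ \to\ \iota\,\Ai(t)\,\iota^*\qquad\text{in the resolvent sense.}
\]
\end{theorem}

At $t=0$ this is the transition of \cite{DLV}, written for singular values. Finally, the noise may be multiplied by a complex number.

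\begin{theorem}[Complex coupling]\label{t:complex}
Let $\sigma\in\CC$ and $t>0$. In the coupling of Theorem \ref{t:soft}, let $\Pi_n$ project onto the step functions, let $W$ be independent, and set
\[
H_n=\Ai^{(n)}+\sigma\Pi_nW_t\Pi_n+\sigma^2n^{1/3}t .
\]
There is a closed, densely defined random operator $H$ with Hilbert--Schmidt resolvent and the following property. Every subsequence has a further subsequence along which, almost surely,
\[
\|(H_n-z)^{-1}-(H-z)^{-1}\|_2\to0\qquad\text{for all }z\notin\operatorname{spec}H,
\]
and the eigenvalues converge with algebraic multiplicity. The same holds with $\Pi_\Lambda(\Ai+\sigma W_t)\Pi_\Lambda+\frac2\pi\sigma^2\sqrt\Lambda\,t$ in place of $H_n$, with the same limit $H$.
\end{theorem}

For $\beta=2$ and $\sigma=i$, the matrix $H_n$ is a shifted elliptic Ginibre matrix in the weakly non-Hermitian regime. So the spectrum of the renormalized operator $\Ai+iW_t$ is, in suitable coordinates, the planar point process of Bender \cite{Be}. The proof applies in the bulk too, which is the regime of \cite{FKS}.

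The proofs rest on one observation. At a \emph{single} spectral parameter, the resolvent and its normalized trace satisfy a closed stochastic differential equation in a Hilbert space, with polynomial coefficients. Several ingredients are borrowed. It\^o's formula for the resolvent and the method of characteristics are standard in finite dimensions, see \cite{SW}. The equation for the trace, and its normalization at infinity, are the basis of the characterization of the Airy$_\beta$ line ensemble by Huang and Zhang \cite{HZ}. Our trace estimate is a simple case of the loop equation argument of Bourgade, Mody and Pain \cite{BMP}. The counterterm is analogous to that of the two-dimensional Anderson Hamiltonian \cite{AC}. We treat only $\beta=1,2$, and we do not describe the process obtained by tridiagonalizing at every time.

Section \ref{s:setup} introduces the state space and the resolvent equation. Section \ref{s:proof} deduces Theorems \ref{t:main}, \ref{t:iff}(i) and \ref{t:other} from four statements that are proved later. Section \ref{s:flow} constructs the flow, and Section \ref{s:hts} proves Theorem \ref{t:hts}. Theorems \ref{t:iff}(ii) and \ref{t:complex} are proved in Section \ref{s:further}. The trace estimates are collected in Section \ref{s:bounds}.

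\section{Matrix Brownian motion as an equation for the resolvent}\label{s:setup}

\subsection{The noise}

Let $\HH$ be a separable complex Hilbert space with a fixed conjugation, and let $M^{\mathsf T}$ denote the transpose. When $\beta=1$, all self-adjoint operators and subspaces are taken to be real, so resolvents satisfy $R^{\mathsf T}=R$. Let $\mathcal S_2$ be the Hilbert--Schmidt class, $\|\cdot\|$ the operator norm, and $\vartheta=2/\beta-1\in\{0,1\}$.

Formally $W_t=\sum_\alpha b_\alpha(t)E_\alpha$. Here the $b_\alpha$ are independent standard Brownian motions in a filtration $\mathcal F_t$, and the $E_\alpha$ are an orthogonal basis of the self-adjoint elements of $\mathcal S_2$ with $\|E_\alpha\|_2^2=2/\beta$. For the hard edge, let $\Gamma$ be $+1$ on the first summand of the Hilbert space and $-1$ on the second. Then $W^c_t=\sum_\alpha b_\alpha(t)E^c_\alpha$ with $E^c_\alpha=(E_\alpha-\Gamma E_\alpha\Gamma)/\sqrt2$.

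A computation with matrix units gives, for $M$ of finite rank,
\begin{equation}\label{e:cov}
\begin{aligned}
\sum_\alpha E_\alpha ME_\alpha&=\tr M+\vartheta M^{\mathsf T},\\
\sum_\alpha E^c_\alpha ME^c_\alpha&=\tr M-\Gamma\tr(\Gamma M)+\vartheta(M^{\mathsf T}-\Gamma M^{\mathsf T}\Gamma).
\end{aligned}
\end{equation}
Let $V=\sum b_\alpha V_\alpha$ stand for either noise. The first line of \eqref{e:cov} and Bessel's inequality give, for $P,Q\in\mathcal S_2$,
\begin{equation}\label{e:noise}
\sum_\alpha\|PV_\alpha Q\|_2^2\le4\|P\|_2^2\|Q\|_2^2,\qquad\sum_\alpha|\tr(PV_\alpha)|^2\le4\|P\|_2^2 .
\end{equation}
So $\int P\,dV\,Q$ and $\int\tr(P\,dV)$ are well defined for continuous adapted $\mathcal S_2$-valued integrands.

\subsection{Normalized operators}

Let $A$ be self-adjoint on a closed subspace $\HH_A$, with resolvent $R(z)\in\mathcal S_2$ for $\Im z>0$ and eigenvalues $\lambda_j$. A \emph{normalization} of $A$ is a function
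\[
s(z)=\gamma+\sum_j\Big(\frac1{\lambda_j-z}-\frac{\lambda_j}{1+\lambda_j^2}\Big),\qquad\gamma\in\R .
\]
It replaces the trace of $R(z)$, which may diverge. Normalizations are characterized by
\begin{equation}\label{e:s}
s(z)-s(w)=(z-w)\tr R(z)R(w),\qquad\Im s(z)=\Im z\,\|R(z)\|_2^2 .
\end{equation}
The $j$th summand equals $(1+\lambda_jz)/((\lambda_j-z)(1+\lambda_j^2))$, so dominated convergence gives
\begin{equation}\label{e:small}
|s(i\eta)|/\eta\to0\qquad\text{as }\eta\to\infty .
\end{equation}

Let $\MM$ be the set of pairs $\bA=(A,s)$. We embed it into the Hilbert space $\mathcal X=\mathcal S_2\times\CC$ by $\bA\mapsto(R(i),s(i))$. The image is described by the equations
\[
R-R^*=2iRR^*=2iR^*R,\qquad\Im s=\|R\|_2^2,
\]
together with $R=R^{\mathsf T}$ if $\beta=1$. It is closed, so $\MM$ is a complete metric space.

The choice of the point $i$ is immaterial. For two resolvents,
\begin{equation}\label{e:move}
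R(z)-R'(z)=\big(1+(z-w)R(z)\big)\big(R(w)-R'(w)\big)\big(1+(z-w)R'(z)\big).
\end{equation}
By this and \eqref{e:s}, the map $(R(w),s(w))\mapsto(R(z),s(z))$ is Lipschitz on bounded sets, locally uniformly in $z$ and $w$.

We call $\bA$ \emph{finite} if $\dim\HH_A<\infty$. Then $s=\tr R-c$ for a real number $c$, the \emph{counterterm}. The \emph{truncation} of $\bA$ is its restriction to the spectral subspace of $[-\Lambda,\Lambda]$, with the same $\gamma$. Truncations are finite and converge to $\bA$.

We call $\bA$ \emph{chiral of index $\nu$} if $\Gamma$ preserves $\HH_A$, $\Gamma A\Gamma=-A$, $\gamma=0$, and $\Gamma$ has trace $-\nu$ on $\ker A$. Truncation preserves this property. A finite chiral element has $c=0$ and satisfies
\begin{equation}\label{e:chiral}
\tr\Gamma R(z)=\frac\nu z,\qquad R(z)\Gamma R(z)=-\frac{\Gamma R(z)+R(z)\Gamma}{2z}.
\end{equation}

\subsection{The resolvent equation}

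Let $\bA$ be finite and $\mathcal F_0$-measurable, and let $\Pi$ project onto $\HH_A$. Its \emph{flow} is
\[
A(t)=A+\Pi V_t\Pi+ct,\qquad s_t=\tr R_t-c .
\]
In the \emph{Hermitian case} $V=W$. In the \emph{chiral case} $V=W^c$ and $\bA$ is chiral of a fixed index $\nu$, which the flow preserves.

Fix $z$. It\^o's formula gives $dR=-R\,dA\,R+R\,dV\,R\,dV\,R$. By \eqref{e:cov} and \eqref{e:chiral}, the pair $(R,s)=(R_t(z),s_t(z))$ solves
\begin{equation}\label{e:sde}
\begin{aligned}
dR&=-R\,dV\,R+\big(sR^2+\vartheta R^3+F\big)\,dt,\\
ds&=-\tr(R^2dV)+\big(s\tr R^2+\vartheta\tr R^3+f\big)\,dt.
\end{aligned}
\end{equation}
In the Hermitian case $F=0$ and $f=0$. In the chiral case
\begin{equation}\label{e:force}
\begin{aligned}
F&=\frac{\nu}{2z^2}(\Gamma R+R\Gamma)+\frac\vartheta{2z}(R^2+\Gamma R\Gamma R),\\
f&=\frac{\nu^2}{z^3}+\frac\vartheta{2z}\tr(R^2+\Gamma R\Gamma R).
\end{aligned}
\end{equation}
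Neither the dimension nor the counterterm appears in these equations, and every term makes sense on $\mathcal X$.

\section{Proof of Theorems \ref{t:main}, \ref{t:iff}(i) and \ref{t:other}}\label{s:proof}

The first ingredient extends the flow from finite elements to all of $\MM$.

\begin{proposition}[The flow]\label{p:flow}
In either case, to each $\mathcal F_0$-measurable $\bA$ corresponds a continuous adapted $\MM$-valued process $\Phi_t(\bA)=(A(t),s_t)$, equal to the flow above when $\bA$ is finite, with these properties.
\begin{enumerate}
\item[(a)] If $\bA_n\to\bA$ in probability, then $\Phi_t(\bA_n)\to\Phi_t(\bA)$ in probability, uniformly on compact time intervals.
\item[(b)] For each $z$, the pair $(R_t(z),s_t(z))$ is the unique continuous solution of \eqref{e:sde} with its initial value.
\item[(c)] Almost surely, $\HH_{A(t)}=\HH_A$ for all $t$.
\end{enumerate}
\end{proposition}

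The next two lemmas upgrade the known static limits to limits in $\MM$.

\begin{lemma}[Convergence of the normalizations]\label{l:norm}
Let $\bA_n=(A_n,s_n)$ be random elements of $\MM$, and suppose that $A_n\to A$ in the norm resolvent sense, in probability. Suppose that for a deterministic function $h(\eta)=o(\eta)$,
\[
\lim_{\eta\to\infty}\limsup_{n\to\infty}\E|s_n(i\eta)-h(\eta)|^2=0 .
\]
Then $A$ has a Hilbert--Schmidt resolvent and an a.s.\ unique normalization $s$ with $s(i\eta)-h(\eta)\to0$ in probability. Moreover $\bA_n\to(A,s)$ in probability.
\end{lemma}

We apply this to three sequences of finite elements, each with an associated function $q$:
\[
\begin{array}{llll}
\text{soft edge:}&A_n=\Ai^{(n)},&c_n=n^{1/3},&q(z)=z,\\[2pt]
\text{bulk:}&A_n=W^{(n)}_{4n},&c_n=0,&q(z)=1/4,\\[2pt]
\text{hard edge:}&A_n=\Big(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\Big),\ X=X^{(n)}_{r^2n},&c_n=0,&q(z)=4/r^2-\nu^2/z^2 .
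\end{array}
\]

\begin{lemma}[Trace estimate]\label{l:loop}
There is an absolute constant $C$ such that in all three cases, for $\Im z\ge1$,
\[
\limsup_{n\to\infty}\big\|s_n(z)^2+q(z)\big\|_{L^2(\PP)}\le C\,\frac{1+|q(z)|^{1/2}}{\Im z}.
\]
\end{lemma}

Let $h$ be the root of $h^2=-q$ in the upper half plane. Since $\Im s_n\ge0$,
\begin{equation}\label{e:root}
|s_n-h|\le|s_n^2+q|/\Im h .
\end{equation}
At $z=i\eta$ the three roots are $e^{3\pi i/4}\sqrt\eta$, $\ i/2$ and $i(4/r^2+\nu^2/\eta^2)^{1/2}$. So the second hypothesis of Lemma \ref{l:norm} holds in each case.

Theorem \ref{t:soft} and \eqref{e:move} with $w=0$ give the first hypothesis at the soft edge. Hence
\begin{equation}\label{e:Astatic}
(\Ai^{(n)},\tr R-n^{1/3})\to(\Ai,s_{\Ai})\qquad\text{in probability,}
\end{equation}
where $s_{\Ai}$ is determined by $s_{\Ai}(i\eta)-e^{3\pi i/4}\sqrt\eta\to0$. The last ingredient makes $s_\Ai$ explicit.

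\begin{lemma}[The counterterm of the Airy operator]\label{l:counter}
If $\lambda_j$ are the eigenvalues of $\Ai$, then $\sum_{\lambda_j\le\Lambda}(\lambda_j-z)^{-1}-\frac2\pi\sqrt\Lambda\to s_{\Ai}(z)$ in probability as $\Lambda\to\infty$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\mathcal F_0$ contain the coupling of Theorem \ref{t:soft}. Write $\Phi_t(\Ai,s_\Ai)=(A(t),s_t)$ and set $\Ai(t)=A(t)-t^2/4$. By Proposition \ref{p:flow}(c) this operator is densely defined. By \eqref{e:move}, the shift by $t^2/4$ does not affect convergence in the resolvent sense.

By Lemma \ref{l:counter}, the restriction of $\Ai$ to the range of $\Pi_\Lambda$, with counterterm $\frac2\pi\sqrt\Lambda$, converges to $(\Ai,s_\Ai)$. Proposition \ref{p:flow}(a) then treats the part of the operator in \eqref{e:main} that acts on this range. On the orthogonal complement that operator is at least $\Ai/2$ when $t\le T$ and $\Lambda$ is large, so its resolvent there tends to $0$ in $\mathcal S_2$. This proves \eqref{e:main}.

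The process $n^{1/6}U_n^*(W^{(n)}_{1+tn^{-1/3}}-W^{(n)}_1)U_n$ is a Hermitian Brownian motion independent of $T_n$. We may realize it as the compression of $W$ to the step functions. The left side of \eqref{e:Ant} is then the flow of $(\Ai^{(n)},\tr R-n^{1/3})$, shifted by $-t^2/4$. Now \eqref{e:Astatic} and Proposition \ref{p:flow}(a) give \eqref{e:Ant}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:iff}(i)]
The restrictions of $A$ to the ranges of $\Pi_N$, with $\gamma=0$, converge in $\MM$. Their counterterms are the sums in the statement. Apply Proposition \ref{p:flow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:other}]
The operator $\mathsf D_{\nu,r}$ is chiral of index $\nu$. By Theorem \ref{t:hard} and Skorokhod's theorem, we may assume that the $j$th smallest singular value of $X^{(n)}_{r^2n}$ converges a.s.\ to the $j$th eigenvalue of $r\mathsf G_\nu^{1/2}$, for each $j$. Let $\varphi_j$ be the real normalized eigenfunctions of $\mathsf G_\nu$. Send the $j$th left and right singular vectors to $(\varphi_j,0,0)$ and $(0,\varphi_j,0)$, and send the kernel onto $\CC^\nu$. The singular values are ordered and their limits tend to infinity, so the embedded matrices converge to $\mathsf D_{\nu,r}$ in the norm resolvent sense. Lemmas \ref{l:norm} and \ref{l:loop} give convergence in $\MM$. The limit has $\gamma=0$, because every approximant does.

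In the bulk, the spectrum of $W^{(n)}_{4n}$ converges in law to Sine$_\beta$ \cite{VV09}. Label the eigenvalues by integers in increasing order, giving the label $0$ to the smallest positive one, and match eigenvectors with equal labels. The same argument gives convergence in $\MM$ to $\mathsf S$, normalized by $s(i\eta)\to i/2$. Let $c_\Lambda$ be the counterterms of its truncations.

In both cases the embeddings are $\mathcal F_0$-measurable. So the noise pulls back to a matrix Brownian motion independent of $\mathcal F_0$, which we use as the increment of the matrix process. All the claims now follow from Proposition \ref{p:flow}(a).
\end{proof}

\section{Convergence of the truncated flows}\label{s:flow}

We need a stability estimate for \eqref{e:sde} and a bound that prevents explosion. We write $y=(R,s)$ and denote the norm of $\mathcal X$ by $|y|$.

\begin{lemma}[Stability]\label{l:stab}
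Let $g:\mathcal X\to\mathcal X$ be Lipschitz on bounded sets. Let $y_n$ and $y_n'$ be continuous adapted solutions of \eqref{e:sde} with the same noise, and with $(F,f)$ equal to $g(y_n)+\rho_n(t)$ and $g(y_n')$ respectively. Let $\tau_n$ be stopping times such that $|y_n|,|y_n'|\le K$ and $|\rho_n|\le\eps_n$ on $[0,\tau_n)$, for constants $K$ and $\eps_n\to0$. If $y_n(0)-y_n'(0)\to0$ in probability, then for every $T$
\[
\sup_{t\le T\wedge\tau_n}|y_n(t)-y_n'(t)|\to0\qquad\text{in probability.}
\]
\end{lemma}

\begin{proof}
The drift is Lipschitz on the ball of radius $K$. So is the noise coefficient, in the norm given by the sum of squares over $\alpha$. This follows from \eqref{e:noise} and
\[
RV_\alpha R-R'V_\alpha R'=(R-R')V_\alpha R+R'V_\alpha(R-R').
\]
Let $u_n(t)=\E\big[\mathbf 1_{\tau_n>0}\sup_{v\le t\wedge\tau_n}|y_n(v)-y_n'(v)|^2\big]$. It\^o's isometry and Doob's inequality give
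\[
u_n(t)\le C\Big(u_n(0)+\eps_n^2+\int_0^tu_n(v)\,dv\Big),\qquad t\le T .
\]
Bounded convergence gives $u_n(0)\to0$, so $u_n(T)\to0$ by Gronwall's lemma. On $\{\tau_n=0\}$ there is nothing to prove.
\end{proof}

\begin{lemma}[No explosion]\label{l:apriori}
Let a continuous $\MM$-valued process solve \eqref{e:sde} at $z=i\eta$, in the Hermitian or the chiral case. Let $0<\delta\le1/(16T)$, and let $\tau$ be the first time that $|s_t|\ge2\delta\eta$. If $\eta\ge\eta_0(T,\delta,\nu)$, then
\[
\PP\big(|s_0|\le\delta\eta,\ \tau\le T\big)\le\frac{32T}{\delta\eta^4}.
\]
\end{lemma}

\begin{proof}
Before $\tau$, \eqref{e:s} gives $\|R\|_2^2\le|s|/\eta\le2\delta$. Also $\|R\|\le1/\eta$. So the drift of $s$ is bounded by
\[
4\delta^2\eta+4\delta/\eta+\nu^2/\eta^3 ,
\]
where $\nu=0$ in the Hermitian case. For large $\eta$ its integral over $[0,T\wedge\tau]$ is at most $\delta\eta/2$. On the event in question, the martingale part must therefore reach $\delta\eta/2$ in absolute value. By \eqref{e:noise}, its quadratic variation grows at rate at most $4\|R^2\|_2^2\le8\delta/\eta^2$. Doob's inequality gives the bound.
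\end{proof}

\begin{proof}[Proof of Proposition \ref{p:flow}]
Let $\bA_n\to\bA$ in probability, with the $\bA_n$ finite. The truncations are one such sequence. Fix $T$ and $\eps>0$, and put $\delta=1/(16T)$. By \eqref{e:small} we can choose $\eta$ so large that $\PP(|s(i\eta)|\ge\delta\eta)<\eps$ and the bound of Lemma \ref{l:apriori} is below $\eps$. For large $n$, the flow of $\bA_n$ then satisfies $|s_t(i\eta)|<2\delta\eta$ on $[0,T]$ with probability at least $1-3\eps$. As long as this inequality holds, $(R_t(i\eta),s_t(i\eta))$ stays in a fixed ball of $\mathcal X$.

Apply Lemma \ref{l:stab} at $z=i\eta$ to the flows of $\bA_n$ and $\bA_{n'}$, with $n,n'\to\infty$, stopped when either one violates the inequality. Since $\eps$ is arbitrary, the flows form a Cauchy sequence in probability in $C([0,T],\MM)$. We define $\Phi_t(\bA)$ as the limit. Interlacing two approximating sequences shows that the limit does not depend on the sequence.

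This proves (a) for finite $\bA_n$. In general, choose a truncation of each $\bA_n$ whose flow is within $1/n$ of $\Phi_t(\bA_n)$ on $[0,n]$ with probability at least $1-1/n$, and use the finite case. By \eqref{e:noise} we can pass to the limit in \eqref{e:sde}, and Lemma \ref{l:stab} gives uniqueness. This proves (b).

For (c), the truncations show that $\HH_{A(t)}\subset\HH_A$. Let $\varphi\in\HH_A$ be $\mathcal F_0$-measurable with $\|\varphi\|\le1$, and set
\[
v_t=-i\eta R_t(i\eta)\varphi\in\HH_{A(t)} .
\]
Then $\|v_t\|\le1$, and $v_0\to\varphi$ as $\eta\to\infty$. Let $\tau$ be as in Lemma \ref{l:apriori}. Before $\tau$, equation \eqref{e:sde} shows that the drift of $v$ has norm at most $2\delta+(2+\nu)/\eta^2$. The quadratic variation of $v$ grows at rate at most $4\|R\|_2^2\le8\delta$.

Letting $\eta\to\infty$ and then $\delta\to0$, we get $\sup_{t\le T}\|v_t-\varphi\|\to0$ in probability. Hence a.s.\ $\varphi\in\HH_{A(t)}$ for all $t\le T$. Apply this to the projections onto $\HH_A$ of a fixed orthonormal basis.
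\end{proof}

\section{The hard-to-soft transition}\label{s:hts}

\begin{proof}[Proof of Theorem \ref{t:hts}]
Put $\nu=2a$, $r=2a^{-1/3}$ and $\kappa=2a^{2/3}$. Write $\mathsf D_a=\mathsf D_{\nu,r}$, and let $s_a$ be its normalization with $\gamma=0$. We first show that
\begin{equation}\label{e:init}
\big(\mathsf D_a-\kappa,\ s_a(\kappa+\cdot)\big)\to\big(\iota\Ai\iota^*,\ s_\Ai\big)\qquad\text{in }\MM,\text{ in probability.}
\end{equation}

Let $L_a=a^{-4/3}(\mathsf G_{2a}-a^2)$. By Theorem \ref{t:hard}, $L_a\to\Ai$ in the norm resolvent sense. On the range of $\iota$, the operator $\mathsf D_a-\kappa$ equals $\iota\,\phi_\kappa(L_a)\,\iota^*$, where
\[
\phi_\kappa(x)=\kappa\big(\sqrt{1+2x/\kappa}-1\big),\qquad x\ge-\kappa/2 .
\]
These functions are increasing and converge locally uniformly to $x$. So $(\phi_\kappa(x)-i)^{-1}-(x-i)^{-1}\to0$ uniformly in $x\ge-\kappa/2$. On the rest of its space, $\mathsf D_a-\kappa\le-\kappa$. Therefore $\mathsf D_a-\kappa\to\iota\Ai\iota^*$ in the norm resolvent sense.

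In the proof of Theorem \ref{t:other} we saw that $s_a$ is the limit in probability of the hard edge functions $s_n$. By Fatou's lemma, $s_a$ satisfies the bound of Lemma \ref{l:loop}, with a constant independent of $a$. At the point $\kappa+z$,
\[
q(\kappa+z)=a^{2/3}\big(1-(1+z/\kappa)^{-2}\big)\to z .
\]
By \eqref{e:root}, for $\eta\ge1$,
\[
\limsup_{a\to\infty}\big\|s_a(\kappa+i\eta)-e^{3\pi i/4}\sqrt\eta\big\|_{L^2(\PP)}\le C/\eta .
\]
Lemma \ref{l:norm}, including its uniqueness statement, now gives \eqref{e:init}.

Next we compare the equations. Let $y_a(t)$ be the resolvent and normalization of the chiral flow of $\mathsf D_a$ at $z=\kappa+i$. It solves \eqref{e:sde} with the terms \eqref{e:force}. We have
\[
\nu/|z|^2\to0,\qquad1/|z|\to0,\qquad\nu^2/z^3\to1/2 .
\]
So $(F,f)\to(0,1/2)$, uniformly on bounded subsets of $\mathcal X$.

For the soft edge, let $s_t$ be as in the proof of Theorem \ref{t:main}, and set
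\[
\hat R_t=(\Ai(t)-i)^{-1},\qquad\hat s_t=s_t(i+t^2/4)+t/2 .
\]
For a finite approximant, the operator is $A+\Pi W_t\Pi+ct-t^2/4$ and $\hat s_t=\tr\hat R_t-c+t/2$. It\^o's formula shows that $(\hat R,\hat s)$ solves \eqref{e:sde} with $(F,f)=(0,1/2)$, and this passes to the limit. The driving noise is $\iota^*W^c\iota$. Hence $y(t)=(\iota\hat R_t\iota^*,\hat s_t)$ solves \eqref{e:sde} with $V=W^c$ and $(F,f)=(0,1/2)$.

Let $\tau_a$ be the first time that $|y|\ge K$ or $|y_a-y|\ge1$. By \eqref{e:init} and Lemma \ref{l:stab} with $g=(0,1/2)$,
\[
\sup_{t\le T\wedge\tau_a}|y_a(t)-y(t)|\to0\qquad\text{in probability.}
\]
In particular $\limsup_a\PP(\tau_a\le T)\le\PP(\sup_{t\le T}|y(t)|\ge K)$. This tends to $0$ as $K\to\infty$, because $y$ is continuous.
\end{proof}

\section{Divergent truncations and complex coupling}\label{s:further}

\subsection{Operators without a Hilbert--Schmidt resolvent}

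\begin{proof}[Proof of Theorem \ref{t:iff}(ii)]
Work in the eigenbasis of $A$. Let $R=(A_N(t)+c_N-i)^{-1}$, and let $R^{(j)}$ be the corresponding resolvent with row and column $j$ removed. Let $w_j$ be the $j$th column of $\Pi_NW_t\Pi_N$ without its diagonal entry. Schur's formula gives
\[
1/R_{jj}=\lambda_j+c_N+W_{jj}(t)-i-w_j^*R^{(j)}w_j .
\]
Given $R^{(j)}$, the quadratic form has mean $t\tr R^{(j)}$ and variance at most $2t^2\|R^{(j)}\|_2^2$. We also have $\|R^{(j)}\|_2^2=\Im\tr R^{(j)}$ and the standard bound $|\tr R-\tr R^{(j)}|\le1$. With $\omega=t\tr R-c_N$, it follows that
\begin{equation}\label{e:schur}
1/R_{jj}=\lambda_j-\omega+\xi_j\,(1+\Im\omega)^{1/2},\qquad\E|\xi_j|^2\le C_t .
\end{equation}

Fix $K$ and $L$, and put $p_j=(1+\lambda_j^2)^{-1}$. By Markov's inequality, outside an event of probability $2C_t/L^2$, the indices with $|\xi_j|\le L$ carry at least half of $\sum_{j\le N}p_j$. If in addition $|\omega|\le K$, then \eqref{e:schur} gives
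\[
\frac Kt\ge\frac{\Im\omega}t=\|R\|_2^2\ge\sum_{j\le N}|R_{jj}|^2\ge c(K,L)\sum_{j\le N}p_j ,
\]
with $c(K,L)>0$. This is impossible for large $N$. Hence $|\omega|\to\infty$ in probability. By \eqref{e:schur}, $R_{jj}\to0$ for each fixed $j$, and so $\|Re_j\|^2=\Im R_{jj}\to0$ for each basis vector $e_j$. Since $\|R\|\le1$, the claim follows.
\end{proof}

\subsection{Non-self-adjoint perturbations}

For complex $\sigma$ the bound $\|R\|\le1/\eta$ is lost. We avoid it by moving the spectral parameter along a characteristic.

\begin{proof}[Proof of Theorem \ref{t:complex}]
Let $\bA_n\to\bA$ in probability be any finite elements, with counterterms $c_n$ and projections $\Pi_n$, and suppose that $\HH_A=\HH$. We prove the statement for $H_n=H_n(t)$, where
\[
H_n(u)=A_n+\sigma\Pi_nW_u\Pi_n+\sigma^2c_nu,
\]
with a limit that does not depend on the sequence. By \eqref{e:Astatic} and Lemma \ref{l:counter} this covers both claims. Constants may depend on $\sigma$ and $t$.

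Fix a small $\delta$, and choose $\eta\ge1/\delta$ with $\PP(\|R_A(i\eta)\|_2\ge\delta)\le\delta$. Let $z_n(u)$ solve
\[
z_n'=-\sigma^2s,\quad z_n(0)=i\eta,\qquad\text{where } R=(H_n(u)-z_n(u))^{-1},\quad s=\tr R-c_n .
\]
The solution exists as long as $R$ stays bounded. In It\^o's formula the term $sR^2$ now cancels, and we get
\begin{equation}\label{e:char}
dR=-\sigma R\,dW\,R+\sigma^2\vartheta R^3\,du,\qquad ds=-\sigma\tr(R^2dW)+\sigma^2\vartheta\tr R^3\,du .
\end{equation}
On the right sides of \eqref{e:char}, replace $R$ by its radial projection onto the ball $\|R\|_2\le2\delta$. By \eqref{e:noise}, the modified coefficients are bounded and globally Lipschitz. So the modified system has unique solutions, which depend continuously in probability on the initial value, uniformly on $[0,t]$ \cite[Chapter 7]{DZ}.

Let $(R^\delta,s^\delta)$ be the modified solution started from $(R_A(i\eta),s(i\eta))$, and put $z^\delta=i\eta-\sigma^2\int_0^ts^\delta_u\,du$. The noise coefficient is $O(\delta^2)$ and the drift is $O(\delta^3)$, so $\E\sup_{u\le t}\|R^\delta_u-R^\delta_0\|_2^2\le C\delta^4$. Hence the event
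\[
\Omega_\delta=\Big\{\sup_{u\le t}\|R^\delta_u\|_2<2\delta\Big\}
\]
has probability at least $1-C\delta$.

Let $\delta$ run through the powers of $1/2$. Almost surely $\Omega_\delta$ holds for all small $\delta$. By a diagonal argument, any subsequence has a further subsequence along which the modified solutions converge a.s., for every $\delta$. On $\Omega_\delta$ they eventually stay inside the ball, and then they solve the unmodified system. Thus $z_n(t)\to z^\delta$ and $(H_n-z_n(t))^{-1}\to R^\delta_t$ in $\mathcal S_2$. By the resolvent identity,
\[
(H_n-z)^{-1}\to\mathcal R(z):=R_t^\delta\big(1-(z-z^\delta)R_t^\delta\big)^{-1}
\]
in $\mathcal S_2$, locally uniformly outside the discrete set where the inverse does not exist. Being this limit, $\mathcal R$ does not depend on $\delta$. By its formula it does not depend on the sequence $\bA_n$. Its values have the same range and kernel as $R^\delta_t$.

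It remains to show that this range is dense and this kernel is trivial. For a unit vector $\varphi$ put $v_u=-i\eta R^\delta_u\varphi$. Then $\|v_0\|\le1$. The drift of $v$ is at most $C\delta^2\|v\|$, and its quadratic variation grows at rate at most $C\delta^2\|v\|^2$. Gronwall's lemma gives $\E\|v_t-v_0\|^2\le C\delta^2$. As $\delta\to0$ we have $v_0\to\varphi$, so $\varphi$ a.s.\ lies in the closure of the range. The same argument for the adjoint of $R^\delta$ shows that the kernel is trivial.

So $\mathcal R$ is the resolvent of the closed, densely defined operator $H=z^\delta+(R^\delta_t)^{-1}$. Integrating around a contour shows that the Riesz projections converge in norm. Hence the eigenvalues converge with algebraic multiplicity.
\end{proof}

\section{Bounds on the resolvent traces}\label{s:bounds}

\begin{proof}[Proof of Lemma \ref{l:norm}]
Let $R_n$ and $R$ be the resolvents of $A_n$ and $A$. For $\eta\ge1$ set $u_n=\|R_n(i\eta)\|_2^2$ and $u=\|R(i\eta)\|_2^2$. By \eqref{e:s}, $u_n\le|s_n(i\eta)|/\eta$. So $\limsup_n\E u_n\to0$ as $\eta\to\infty$. The Hilbert--Schmidt norm is lower semicontinuous under norm convergence, so $\E u\to0$ by Fatou's lemma. In particular $R(i)\in\mathcal S_2$ a.s.

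Split $R_n(i)$ into the parts from the eigenvalues inside and outside $[-\eta,\eta]$. The first part has rank at most $2\eta^2u_n$. The second has operator norm at most $1/\eta$ and squared Hilbert--Schmidt norm at most $2u_n$. Splitting $R(i)$ in the same way, we obtain
\[
\|R_n(i)-R(i)\|_2\le\sqrt{2\eta^2(u_n+u)}\,\Big(\|R_n(i)-R(i)\|+\frac2\eta\Big)+\sqrt{2u_n}+\sqrt{2u}.
\]
Letting $n\to\infty$ and then $\eta\to\infty$ shows that $R_n(i)\to R(i)$ in $\mathcal S_2$, in probability.

By \eqref{e:s},
\[
s_n(i)=\big(s_n(i\eta)-h(\eta)\big)+h(\eta)+i(1-\eta)\tr R_n(i)R_n(i\eta).
\]
For fixed $\eta$ the last term converges in probability, and the first is small when $\eta$ is large. So $s_n(i)$ is Cauchy in probability, and $\bA_n$ converges in $\MM$ to some $(A,s)$. Fatou's lemma gives $s(i\eta)-h(\eta)\to0$ in $L^2(\PP)$. This determines $s$, since two normalizations differ by a constant.
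\end{proof}

\begin{proof}[Proof of Lemma \ref{l:loop}]
In each case $A_n$ has the same spectrum, in law, as the compression of $\kappa+V_\tau$ to a subspace of dimension $d$. The parameters are
\[
\begin{array}{lllll}
\text{soft edge:}&V=W,&d=n,&\kappa=2n^{2/3},&\tau=n^{1/3},\\
\text{bulk:}&V=W,&d=n,&\kappa=0,&\tau=4n,\\
\text{hard edge:}&V=W^c,&d=2n+\nu,&\kappa=0,&\tau=r^2n/2 .
\end{array}
\]
Set $\nu=0$ in the first two cases. Write $\eta=\Im z$, $s=s_n(z)$ and $m=\tr R(z)=s+c_n$. Define
\[
P=m^2-\frac{\nu^2}{z^2}+\frac{d+(z-\kappa)m}{\tau}=s^2+p_ns+q_n .
\]
Substituting the parameters gives $p_n=z/\tau\to0$ and $q_n\to q(z)$.

We have $\tr(V_\tau R)=d+(z-\kappa)m$. By \eqref{e:cov} and \eqref{e:chiral},
\[
\sum_\alpha\tr(V_\alpha RV_\alpha R)=m^2-\nu^2/z^2+e,\qquad|e|\le2\|R\|_2^2 .
\]
Let $\partial_\alpha$ be the derivative with respect to $b_\alpha(\tau)$. Gaussian integration by parts in $\E[\tr(V_\tau R)\bar P]$ yields
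\[
\E\big[(P+e)\bar P\big]=\E\sum_\alpha\tr(V_\alpha R)\,\partial_\alpha\bar P,\qquad|\partial_\alpha\bar P|=|2s+p_n|\,|\tr(V_\alpha R^2)| .
\]
Now use Cauchy--Schwarz, \eqref{e:noise}, and the bounds $\|R\|_2^2\le|s|/\eta$ and $\|R^2\|_2\le\|R\|_2/\eta$. We get
\[
\E|P|^2\le\frac2\eta\,\E|P||s|+\frac4{\eta^2}\,\E|2s+p_n||s| ,
\]
and therefore $\E|P|^2\le C\eta^{-2}\,\E(|s|^2+|p_n|^2)$.

The definition of $P$ gives $|s|^2\le2|P|+2|q_n|+|p_n|^2$. So $x=\|P\|_{L^2(\PP)}$ satisfies $x^2\le C\eta^{-2}(x+|q_n|+|p_n|^2)$, which implies
\[
x\le C\eta^{-2}+C\eta^{-1}(|q_n|+|p_n|^2)^{1/2}.
\]
In particular $\E|s|^2$ is bounded in $n$, so $p_ns\to0$ in $L^2(\PP)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:counter}]
Write $s=s_\Ai$ and $h(z)=i\sqrt z$. By Lemma \ref{l:loop}, \eqref{e:root}, \eqref{e:Astatic} and Fatou's lemma,
\begin{equation}\label{e:ll}
\|s(z)-h(z)\|_{L^2(\PP)}\le C/\Im z\qquad\text{for }\Re z\ge0,\ \Im z\ge1 .
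\end{equation}
Let $N(x)$ be the number of eigenvalues in $(0,x]$. We have
\[
\Im\int_i^{x+i}s(z)\,dz=\sum_j\big(\arctan(x-\lambda_j)-\arctan(-\lambda_j)\big).
\]
Insert $\arctan u=\frac\pi2\operatorname{sgn}u-\frac u{1+u^2}+O\big(\frac1{1+u^2}\big)$. The terms $u/(1+u^2)$ add up to $\Re(s(x+i)-s(i))$. The error terms are bounded by a multiple of $\Im s(x+i)+\Im s(i)$. Hence
\[
N(x)=\frac1\pi\Im\int_i^{x+i}s(z)\,dz+O\big(|s(i)|+|s(x+i)|\big).
\]
For $x\ge1$, deform the path to the polygon through $i$, $ix$, $x+ix$ and $x+i$. By \eqref{e:ll}, replacing $s$ by $h$ on it costs $O(1+\log x)$ in $L^2(\PP)$. So $D(x)=N(x)-\frac2{3\pi}x^{3/2}$ satisfies $\|D(x)\|_{L^2(\PP)}\le C\sqrt x$ for $x\ge1$.

A direct computation gives
\[
\int_0^\Lambda\frac{\sqrt x\,dx}{\pi(x-z)}-\frac2\pi\sqrt\Lambda\to h(z).
\]
Summation by parts and the bound on $D$ then show that the expression in the lemma converges in probability to
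\[
\tilde s(z)=h(z)+\sum_{\lambda_j\le0}\frac1{\lambda_j-z}+\int_0^\infty\frac{D(x)}{(x-z)^2}\,dx .
\]
The sum is finite because $\Ai$ is bounded below. As a limit of normalizations of restrictions of $\Ai$, the function $\tilde s$ satisfies \eqref{e:s}. The bound on $D$ also gives $\tilde s(i\eta)-h(i\eta)\to0$ in probability. By the uniqueness in Lemma \ref{l:norm}, $\tilde s=s_\Ai$.
\end{proof}

\end{document}
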